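\documentclass{amsart}
\usepackage{amssymb,amsmath,mathtools,enumerate}
\usepackage{a4wide}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
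\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\jap}{\langle\nabla\rangle}

\begin{document}

\title[Global stability of negative-regularity mixing]{Global stability of negative-regularity mixing\\ and the stochastic Boussinesq system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Agresti, Cooperman and Flynn proved that negative-regularity mixing persists under uniformly small perturbations of the scalar--velocity process. We prove a global version. The perturbation may be arbitrarily large, provided that it is small where the scalar is already well mixed and that such states can be reached with positive probability. As an application, we show that the stochastically forced two-dimensional Boussinesq system mixes its own temperature exponentially fast. The result holds with ordinary viscosity, for every buoyancy coefficient and every bounded initial temperature, uniformly in the thermal diffusivity $\kappa\geq0$, and with as few as four forced modes.
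\end{abstract}
\maketitle

\section{Introduction}

Let $\theta_t$ be a mean-zero scalar carried by a random incompressible velocity field $u_t$ on a closed manifold $M$, so that
\begin{equation}\label{eq:transport}
\partial_t\theta_t+u_t\cdot\nabla\theta_t=0 .
\end{equation}
Bedrossian, Flynn and Punshon-Smith~\cite{BFPS24} showed that many random flows satisfy
\begin{equation}\label{eq:nrm}
\E\|\theta_t\|_{H^{-\delta}}\leq Ce^{-\gamma t}\|\theta_0\|_{H^{-\delta}}
\end{equation}
for some $\delta,\gamma>0$. This property is called \emph{negative-regularity mixing}. Since the same norm appears on both sides, it can be checked at a single time and then iterated.

Agresti, Cooperman and Flynn~\cite{ACF26} used this feature to prove that \eqref{eq:nrm} survives perturbations that are small at every state of the system. Their theorem reaches \emph{active} scalars, which feed back into the velocity, but only when the feedback is weak.

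Our purpose is to remove the uniform smallness. The force exerted by an active scalar is typically controlled by a negative Sobolev norm of that scalar. However large the coupling constant, the scalar is therefore almost passive once it is well mixed. It suffices that the noise can produce a well-mixed state occasionally.

\subsection{Illustration of the main results}
The abstract result is Theorem~\ref{thm:main}. It starts from the same contraction and super-Lyapunov assumptions as~\cite{ACF26}, and replaces their smallness condition by three weaker ones:
\begin{itemize}
\item the perturbation is bounded, with an arbitrary constant;
\item it is small at states where the velocity is of moderate size and $\|\theta\|_{H^{-\delta}}\leq r$, for some $r>0$;
\item states with $\|\theta\|_{H^{-\delta}}$ arbitrarily small are reached with positive probability.
\end{itemize}
The conclusion is exponential decay from every initial state. The stability theorem of~\cite{ACF26} is the special case in which the second condition holds everywhere (Remark~\ref{rem:compare}). The third condition is also necessary (Remark~\ref{rem:necessary}).

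\subsubsection{Thermally driven active scalars}
In Section~\ref{sec:bouss} we apply the theorem to the Boussinesq system on $\T^2=\R^2/(2\pi\Z)^2$,
\begin{equation}\label{eq:bouss}
\begin{cases}
\partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega+g\,\partial_1\theta+\dot F,\qquad u=\nabla^\perp\Delta^{-1}\omega,\\
\partial_t\theta+u\cdot\nabla\theta=\kappa\Delta\theta .
\end{cases}
\end{equation}
Here $\nu>0$, $g\in\R$, $\kappa\geq0$, and $\dot F$ is white in time. Theorem~\ref{thm:bouss} gives, for \emph{every} $g$ and all mean-zero $\theta_0$ with $\|\theta_0\|_{L^\infty}\leq1$,
\[
\E\|\theta_t\|_{H^{-\delta}}\leq Ce^{-\gamma t}e^{\sigma_0\|\omega_0\|_{L^2}^2}\|\theta_0\|_{H^{-\delta}},
\]
with constants independent of $\kappa\geq0$. Higher moments decay as well, for smaller $\delta$. Rescaling $\theta$ only changes $g$, so all bounded temperatures are covered.

The previous result~\cite[Theorem~6.1]{ACF26} requires $|g|$ to be small, hyperviscosity in place of $\nu\Delta$, and noise on every Fourier mode. The passage to ordinary viscosity is left open there, even for small $g$. Theorem~\ref{thm:bouss} removes all three restrictions.

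\subsubsection{Enhanced dissipation and the asymptotic rate}
For $\kappa>0$ we deduce that the temperature dissipates in $L^2$ on the time scale $\log(1/\kappa)$. For $\kappa=0$ we show that, almost surely,
\[
\limsup_{t\to\infty}t^{-1}\log\|\theta_t\|_{H^{-\delta}}\leq-\gamma_*<0,
\]
where $\gamma_*$ depends neither on $g$ nor on the initial data. Strong buoyancy may delay mixing, but this bound on the eventual rate is unaffected.

\subsection{Background}

\subsubsection{Random dynamical systems}
Dolgopyat, Kaloshin and Koralov~\cite{DKK04} derived exponential mixing of stochastic flows from ergodicity of the two-point motion. Estimates without loss of derivatives were proved in~\cite{BFPS24} and, for independent maps that are coexpanding on average, by DeWitt and Dolgopyat~\cite{DD25}. The stability results in~\cite{DD25} rest on the spectral perturbation theory of Keller and Liverani~\cite{KL99}. In all of these works the scalar is passive.

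\subsubsection{Stochastic fluids}
For the two-dimensional stochastic Navier--Stokes equations, Bedrossian, Blumenthal and Punshon-Smith proved Lagrangian chaos, passive scalar mixing and enhanced dissipation under nondegenerate forcing~\cite{BBPS22a,BBPS22b,BBPS21}. Cooperman and Rowan~\cite{CR26} extended the first two results to the degenerate forcing of Hairer and Mattingly~\cite{HM06}. For the randomly forced Boussinesq system, ergodicity with $\kappa>0$ and noise in the temperature equation is proved in~\cite{FGRT15}, and Lagrangian chaos is studied in~\cite{CZ26}. We know of no earlier theorem on mixing of the temperature in \eqref{eq:bouss} with $\kappa=0$ and $g\neq0$.

\subsubsection{Relationship with other works and open questions}
The one-step comparison in Section~\ref{sec:prelim} and the use of H\"older's inequality in Section~\ref{sec:proof} follow~\cite{ACF26}, as does the treatment of diffusion as a random perturbation of the flow. The excursion argument in Lemma~\ref{lem:excursion} is of a classical type~\cite{MT09}. Our controllability argument uses the saturation method of Agrachev and Sarychev~\cite{AS06}, in the short-time form of~\cite{GHM18}; related results on controlling flow maps and scalars appear in~\cite{Ner15,KNRT25}. The passive estimate in Proposition~\ref{prop:passive} is essentially due to~\cite{BFPS24}. We include a short proof, modeled on~\cite{BFPS24,DD25}, because we need all moments and an $L^2$ weight.

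Our constants come from compactness arguments. In particular, we do not estimate how long a strongly stratified state persists.

\medskip
\noindent\textbf{Notation.} A subscript $0$ on a function space means mean zero. An unlabeled norm $\|\cdot\|$ of a function is the $L^2$ norm. The value of $C$ may differ between occurrences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Sobolev spaces and pushforwards}
Let $M$ be a closed connected Riemannian manifold of dimension $d$. We put $\jap=(1-\Delta)^{1/2}$ and $\|f\|_{H^a}=\|\jap^af\|$. For a $C^1$ diffeomorphism $h\in\Diff^1(M)$, define
\[
\langle h_*\theta,f\rangle=\langle\theta,f\circ h\rangle,\qquad L(h)=\max\{\Lip(h),\Lip(h^{-1})\}\geq1 .
\]
Given $\delta\in[0,1]$, we write $s=d/2+\delta$.

\begin{lemma}\label{lem:push}
We have $\|h_*\theta\|_{H^{-\delta}}\leq L(h)^s\|\theta\|_{H^{-\delta}}$. If $h$ preserves volume, then $s$ may be replaced by $\delta$.
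\end{lemma}
\begin{proof}
The map $f\mapsto f\circ h$ has norm at most $L(h)^{d/2}$ on $L^2$ and at most $L(h)^{d/2+1}$ on $H^1$. The factor $L(h)^{d/2}$ comes from the Jacobian and is absent if $h$ preserves volume. Interpolate and take adjoints.
\end{proof}

\subsection{A distortion functional}
For $p\geq1$ and probability measures $\mu,\tilde\mu$ on $\Diff^1(M)$, set
\begin{equation}\label{eq:D}
\mathfrak c(\varphi,\psi)=L(\psi)^s\big(1-L(\psi\circ\varphi^{-1})^{-s}\big),\qquad
\cD_p[\mu,\tilde\mu]=\inf_\pi\Big(\int\mathfrak c^p\,\dif\pi\Big)^{1/p},
\end{equation}
where $\pi$ ranges over the couplings of $\mu$ and $\tilde\mu$.

\begin{lemma}\label{lem:compare}
For every $\theta\in H^{-\delta}$,
\[
\Big(\int\|\psi_*\theta\|_{H^{-\delta}}^p\,\dif\tilde\mu(\psi)\Big)^{1/p}\leq\Big(\int\|\varphi_*\theta\|_{H^{-\delta}}^p\,\dif\mu(\varphi)\Big)^{1/p}+\cD_p[\mu,\tilde\mu]\,\|\theta\|_{H^{-\delta}}.
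\]
\end{lemma}
\begin{proof}
Lemma~\ref{lem:push} gives $\|\varphi_*\theta\|_{H^{-\delta}}\geq L(\psi\circ\varphi^{-1})^{-s}\|\psi_*\theta\|_{H^{-\delta}}$. Applying it again,
\[
\|\psi_*\theta\|_{H^{-\delta}}-\|\varphi_*\theta\|_{H^{-\delta}}\leq\mathfrak c(\varphi,\psi)\|\theta\|_{H^{-\delta}}.
\]
Now use Minkowski's inequality in $L^p(\pi)$.
\end{proof}

\section{Setup and abstract results}

\subsection{Reference and perturbed systems}
Fix a measurable space $Z$, a measurable function $V\colon Z\to[0,\infty)$, and exponents $\delta\in(0,1)$ and $p\geq1$. In applications $z\in Z$ is the state of the fluid. The \emph{reference system} assigns to each $z$ a probability measure $\mu_z$ on $\Diff^1(M)$.

\begin{assumption}[Contraction of the reference system]\label{ass:ref}
There is $\beta\in(0,1)$ such that
\[
\Big(\int\|\varphi_*\theta\|_{H^{-\delta}}^p\,\dif\mu_z(\varphi)\Big)^{1/p}\leq\beta e^{V(z)}\|\theta\|_{H^{-\delta}}\qquad\text{for all }z\in Z,\ \theta\in H_0^{-\delta}.
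\]
\end{assumption}

The \emph{perturbed system} is a Markov chain $X_n=(z_n,\theta_n)$ on a measurable set $\cX\subset Z\times H^{-\delta}_0$. When the chain starts from $x=(z,\theta)$, we require that $\theta_1$ be a conditional expectation of $\psi_*\theta$, where $\psi$ is a random diffeomorphism with law $\tilde\mu_x$. Pure transport corresponds to $\theta_1=\psi_*\theta$, and the conditional expectation accommodates diffusion. The law of $(z_1,\psi)$ may depend on $\theta$. We abbreviate $\cD(x)=\cD_p[\mu_z,\tilde\mu_x]$.

\begin{assumption}[Super-Lyapunov bound]\label{ass:lyap}
There are $\alpha,K>1$ with $\beta K^{1/(\alpha-1)}<1$ such that $\E_xe^{\alpha V(z_1)}\leq Ke^{V(z)}$ for all $x=(z,\theta)\in\cX$.
\end{assumption}

These correspond to Assumptions~3.1 and~3.2 of~\cite{ACF26}.

\subsection{Statement of the abstract result}

\begin{theorem}[Global stability]\label{thm:main}
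Suppose that Assumptions~\ref{ass:ref} and~\ref{ass:lyap} hold. Fix positive numbers $q,\eps,\lambda,\Lambda$ with
\begin{equation}\label{eq:params}
q<\frac{p(\alpha-1)}{p+\alpha-1},\qquad(\beta+\eps)K^{1/(\alpha-1)}<\lambda<1 .
\end{equation}
There are $R<\infty$ and $0<\chi\leq\alpha(p-q)/(pq)$, depending only on $p,q,\alpha,\beta,K,\eps,\lambda,\Lambda$, with the following property. Let $r\in(0,\infty]$, put
\[
\cN=\{(z,\theta)\in\cX:V(z)\leq R,\ \|\theta\|_{H^{-\delta}}>r\},
\]
and assume:
\begin{enumerate}[\rm(i)]
\item \emph{Boundedness.} $\cD(x)\leq\Lambda e^{V(z)}$ for all $x=(z,\theta)\in\cX$.
\item \emph{Local smallness.} $\cD(x)\leq\eps e^{V(z)}$ whenever $V(z)\leq R$ and $\|\theta\|_{H^{-\delta}}\leq r$.
\item \emph{Accessibility.} The norm $\|\theta\|_{H^{-\delta}}$ is bounded on $\cN$, and there is $R'<\infty$ such that for each $\eta>0$ there is $n_0\geq1$ with
\begin{equation}\label{eq:access}
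\inf_{x\in\cN}\P_x\big(V(z_{n_0})\leq R',\ \|\theta_{n_0}\|_{H^{-\delta}}\leq\eta\big)>0 .
\end{equation}
\end{enumerate}
Then there are $C,\gamma>0$ such that, for all $x=(z_0,\theta_0)\in\cX$ and $n\geq0$,
\begin{equation}\label{eq:main}
\E_x\Big[e^{q\chi V(z_n)}\|\theta_n\|_{H^{-\delta}}^q\Big]\leq Ce^{-\gamma n}e^{q\chi V(z_0)}\|\theta_0\|_{H^{-\delta}}^q .
\end{equation}
Moreover, $\sup_n\lambda^{-n}\|\theta_n\|_{H^{-\delta}}<\infty$ almost surely.
\end{theorem}

\begin{remark}[The uniformly small case]\label{rem:compare}
Let $d^1$ be the $C^1$ distance of~\cite{ACF26}, and let $L_0=L(\varphi)+L(\psi)$. The chain rule gives $L(\psi\circ\varphi^{-1})\leq1+CL_0d^1(\varphi,\psi)$, and hence
\[
\mathfrak c(\varphi,\psi)^p\leq CL_0^{ps+1}\min\{1,d^1(\varphi,\psi)\}.
\]
Thus $\cD_p^p$ is at most a constant times the Wasserstein functional used there. Their smallness hypothesis therefore gives (i) and (ii) with $r=\infty$, after multiplying their $\eps$ by a constant. Then $\cN$ is empty and (iii) is vacuous, so \eqref{eq:main} recovers the decay obtained by combining Theorems~3.4 and~3.6 of~\cite{ACF26}.

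In this case the endpoint value of $q$ is also admissible: take $\chi=\alpha/(\alpha-1)$ and $R=\infty$ in the proof. The equivalent norm on $H^{-\delta}$ chosen in~\cite{ACF26} may be used too, since it satisfies Lemma~\ref{lem:push} and the proof needs nothing else about the norm.
\end{remark}

\begin{remark}[Necessity of accessibility]\label{rem:necessary}
Suppose that $\|\theta\|_{H^{-\delta}}$ is bounded on $\cN$. Assumption~\ref{ass:lyap} and Jensen's inequality give $\E_xe^{V(z_n)}\leq K^{1/(\alpha-1)}e^{V(z_0)}$ for all $n$. By Markov's inequality, \eqref{eq:main} then implies \eqref{eq:access}. So, given the other hypotheses, accessibility is equivalent to exponential mixing.
\end{remark}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We shall find a function of the state that contracts in expectation outside $\cN$. The next lemma shows that visits to $\cN$ do not destroy its decay. Write $Q\cV(x)=\E_x\cV(X_1)$.

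\begin{lemma}[Excursions]\label{lem:excursion}
Let $\cV\colon\cX\to[0,\infty)$ be measurable. Suppose that there are $\rho\in(0,1)$, $v_0,K_1,c>0$ and $n_0\geq1$ such that $Q\cV\leq\rho\cV$ outside $\cN$, while for $x\in\cN$,
\[
\cV(x)\geq v_0,\qquad Q\cV(x)\leq K_1,\qquad\P_x\big(\cV(X_{n_0})\leq v_0/2\big)\geq c .
\]
Then $\E_x\cV(X_n)\leq Ce^{-\gamma n}\cV(x)$ for some $C,\gamma>0$, and $\sup_n\rho^{-n}\cV(X_n)<\infty$ almost surely.
\end{lemma}
\begin{proof}
Define
\[
\tau_0=\inf\{n\geq0:X_n\in\cN\},\qquad\tau_{k+1}=\inf\{n\geq\tau_k+n_0:X_n\in\cN\}.
\]
The process $\rho^{-n}\cV(X_n)$, stopped at $\tau_0$, is a nonnegative supermartingale. Therefore
\begin{equation}\label{eq:hit}
\P_x(\tau_0<\infty)\leq\E_x[\rho^{-\tau_0};\tau_0<\infty]\leq\cV(x)/v_0\qquad\text{for all }x .
\end{equation}

Let $x\in\cN$. Since $Q\cV\leq\rho\cV+K_1\mathbf 1_\cN$, we have $\E_x\cV(X_{n_0})\leq K_1/(1-\rho)$. Applying \eqref{eq:hit} at time $n_0$ gives
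\begin{align*}
\E_x[\rho^{-\tau_1};\tau_1<\infty]&\leq D\coloneqq\frac{\rho^{-n_0}K_1}{(1-\rho)v_0},\\
\P_x(\tau_1<\infty)&\leq\E_x\min\{1,\cV(X_{n_0})/v_0\}\leq1-c/2 .
\end{align*}
By H\"older's inequality, for a sufficiently small $a\in(0,1)$,
\[
\E_x[\rho^{-a\tau_1};\tau_1<\infty]\leq D^a(1-c/2)^{1-a}\eqqcolon\rho_1<1 .
\]
The strong Markov property and \eqref{eq:hit} now give $\E_x[\rho^{-a\tau_k};\tau_k<\infty]\leq\rho_1^k\cV(x)/v_0$ for every $x\in\cX$. Each visit to $\cN$ occurs in one of the intervals $[\tau_k,\tau_k+n_0)$, so
\begin{equation}\label{eq:visits}
\sum_{j\geq0}\rho^{-aj}\P_x(X_j\in\cN)\leq\frac{n_0\rho^{-an_0}}{(1-\rho_1)v_0}\,\cV(x).
\end{equation}
Iterating $Q\cV\leq\rho\cV+K_1\mathbf 1_\cN$ and using \eqref{eq:visits}, we obtain
\[
\E_x\cV(X_n)\leq\rho^n\cV(x)+K_1\sum_{j<n}\rho^{n-1-j}\P_x(X_j\in\cN)\leq C\rho^{an}\cV(x).
\]

Finally, for each $j$, the process $(\rho^{-n}\cV(X_n))_{n\geq j}$ stopped at the first visit to $\cN$ at or after time $j$ is a nonnegative supermartingale. It is thus almost surely bounded. By \eqref{eq:visits}, the chain visits $\cN$ only finitely often, so almost surely one of these processes is never stopped.
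\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first condition in \eqref{eq:params} says that $pq/(p-q)<\alpha-1$. We may therefore choose $\chi$ slightly larger than $\alpha/(\alpha-1)$ so that
\[
\frac{\chi pq}{p-q}\leq\alpha,\qquad(\beta+\eps)K^{\chi/\alpha}\leq\lambda,\qquad\vartheta\coloneqq\chi-1-\frac\chi\alpha>0 .
\]
Then choose $R$ with $(\beta+\Lambda)K^{\chi/\alpha}e^{-\vartheta R}\leq\lambda$. Put $\cV(z,\theta)=e^{q\chi V(z)}\|\theta\|_{H^{-\delta}}^q$.

Jensen's inequality, Lemma~\ref{lem:compare} and Assumption~\ref{ass:ref} give
\[
\big(\E_x\|\theta_1\|^p_{H^{-\delta}}\big)^{1/p}\leq\big(\beta e^{V(z)}+\cD(x)\big)\|\theta\|_{H^{-\delta}}.
\]
By H\"older's inequality, Jensen's inequality and Assumption~\ref{ass:lyap},
\begin{align*}
(Q\cV(x))^{1/q}&\leq\Big(\E_xe^{\frac{\chi pq}{p-q}V(z_1)}\Big)^{\frac{p-q}{pq}}\big(\E_x\|\theta_1\|^p_{H^{-\delta}}\big)^{1/p}\\
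&\leq K^{\chi/\alpha}\big(\beta+e^{-V(z)}\cD(x)\big)e^{-\vartheta V(z)}\,\cV(x)^{1/q}.
\end{align*}
The coefficient of $\cV(x)^{1/q}$ is at most $\lambda$ outside $\cN$. This follows from (i) when $V(z)>R$, and from (ii) otherwise. On $\cN$ the coefficient is bounded by (i), and $\cV$ is bounded by (iii).

If $\cN$ is empty, both conclusions are immediate. Otherwise, apply Lemma~\ref{lem:excursion} with $\rho=\lambda^q$ and $v_0=r^q$. Its last hypothesis is \eqref{eq:access} with $\eta=2^{-1/q}e^{-\chi R'}r$.
\end{proof}

\section{Thermally driven active scalars}\label{sec:bouss}

We now consider \eqref{eq:bouss}, with $\nabla^\perp=(-\partial_2,\partial_1)$. Let $e_k=\sin(k\cdot x)$ if $k$ is lexicographically positive and $e_k=\cos(k\cdot x)$ otherwise. The forcing is
\[
F_t=\sum_{k\in\Z^2\setminus\{0\}}\zeta_ke_kW^k_t,
\]
where the $W^k$ are independent Brownian motions. Write $\mathcal Z=\{k:\zeta_k\neq0\}$.

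\begin{assumption}\label{ass:noise}
One of the following holds.
\begin{itemize}
\item[(N)] $c|k|^{-\ell}\leq|\zeta_k|\leq C|k|^{-\ell}$ for all $k\neq0$, for some $c,C>0$ and $\ell>4$.
\item[(D)] $\mathcal Z=-\mathcal Z$ is finite, generates $\Z^2$, and contains two vectors of different lengths.
\end{itemize}
\end{assumption}

For example, (D) holds for $\mathcal Z=\{\pm(1,0),\pm(1,1)\}$. In both cases $F$ has continuous paths in $H^3_0$. Let
\[
\cB=\{\theta\in L^\infty_0(\T^2):\|\theta\|_{L^\infty}\leq1\}.
\]
On $\cB$, the weak $L^2$ topology and the $H^{-\delta}$ topologies, $\delta>0$, all coincide and are compact. We always use this topology. In this section constants may depend on $\nu$ and $(\zeta_k)$.

\begin{theorem}[Mixing for arbitrary buoyancy]\label{thm:bouss}
Let $\nu>0$ and let Assumption~\ref{ass:noise} hold. There is $\sigma_0>0$ such that, for each $q\geq1$, there are $\delta\in(0,1)$ and $\gamma_*>0$ with the following property. For every $G>0$ there are $C,\gamma>0$ such that, for all $|g|\leq G$, $\kappa\geq0$, $\omega_0\in L^2_0$ and $\theta_0\in\cB$, the solution of \eqref{eq:bouss} satisfies
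\begin{equation}\label{eq:mix}
\E\|\theta_t\|_{H^{-\delta}}^q\leq Ce^{-\gamma t}e^{\sigma_0\|\omega_0\|^2}\|\theta_0\|_{H^{-\delta}}^q,\qquad t\geq0 .
\end{equation}
If $\kappa>0$, then
\begin{equation}\label{eq:diss}
\E\|\theta_t\|_{L^2}^q\leq C(1+\kappa^{-1})^{q\delta/2}e^{-\gamma t}e^{\sigma_0\|\omega_0\|^2}\|\theta_0\|_{H^{-\delta}}^q,\qquad t\geq1 .
\end{equation}
If $\kappa=0$, then almost surely
\begin{equation}\label{eq:rate}
\limsup_{t\to\infty}t^{-1}\log\|\theta_t\|_{H^{-\delta}}\leq-\gamma_* .
\end{equation}
\end{theorem}

\begin{remark}[Consequences]
For a general nonzero $\theta_0\in L^\infty_0$, apply the theorem to $\theta/\|\theta_0\|_{L^\infty}$, with buoyancy coefficient $g\|\theta_0\|_{L^\infty}$. It follows that every stationary measure of \eqref{eq:bouss} on $L^2_0\times L^\infty_0$ is carried by $\{\theta=0\}$. There is thus exactly one, namely that of the Navier--Stokes system. Also, when $\kappa=0$, we have $\|\theta_0\|^2\leq\|\theta_t\|_{H^{-\delta}}\|\theta_t\|_{H^\delta}$. So $\|\theta_t\|_{H^\delta}$ almost surely grows at least exponentially for every nonzero datum.
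\end{remark}

We prove the theorem in Subsection~\ref{ss:proof}, after checking the hypotheses of Theorem~\ref{thm:main}.

\subsection{A priori estimates}
We first treat $F\in C([0,T];H^3_0)$, with $F_0=0$, as a fixed path. A solution is a distributional solution with $\omega\in C([0,T];L^2_0)\cap L^2(0,T;H^1)$ and $\theta\in C([0,T];\cB)$. Set
\[
S_T=\sup_{t\leq T}\|F_t\|_{H^3},\qquad\cE_T=\sup_{t\leq T}\|\omega_t\|^2+\nu\int_0^T\|\nabla\omega_t\|^2\dif t,\qquad A_T=\int_0^T\|u_t\|_{C^{9/8}}\dif t .
\]
The H\"older norm is normalized to dominate $\|\nabla u_t\|_{L^\infty}$.

The next estimate is what makes hyperviscosity unnecessary. The important point is that the exponent $3/4$ is less than one.

\begin{lemma}\label{lem:pathwise}
Let $|g|\leq G$ and $\kappa\geq0$. For any solution, $\cE_T$ is bounded in terms of $T$, $G$, $S_T$ and $\|\omega_0\|$, uniformly on bounded sets of these quantities. Moreover, with $C=C(T,G)$,
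\begin{equation}\label{eq:pathwise}
A_T\leq C(1+\cE_T+S_T)^{3/4},\qquad\|\omega_T\|_{H^{1/4}}\leq C(1+\cE_T+S_T).
\end{equation}
\end{lemma}
\begin{proof}
The function $\xi=\omega-F$ solves $\partial_t\xi+u\cdot\nabla\xi+u\cdot\nabla F=\nu\Delta\xi+\nu\Delta F+g\partial_1\theta$. Hence
\[
\tfrac{\dif}{\dif t}\|\xi\|^2+\nu\|\nabla\xi\|^2\leq C(1+S_T)\big(\|\xi\|^2+S_T^2+1\big),
\]
and Gr\"onwall's inequality bounds $\cE_T$. Next, Duhamel's formula reads
\[
\omega_t=e^{\nu t\Delta}\omega_0+\int_0^te^{\nu(t-t')\Delta}\big(g\partial_1\theta-\operatorname{div}(u\omega)\big)\dif t'+\Big(F_t+\nu\int_0^te^{\nu(t-t')\Delta}\Delta F\,\dif t'\Big).
\]
The last bracket is bounded by $CS_T$ in $H^2\subset C^{1/4}$. For $t\leq T$ we have the heat kernel bounds
\[
\|e^{\nu t\Delta}f\|_{C^{1/4}}\leq Ct^{-5/8}\|f\|,\qquad\|e^{\nu t\Delta}\nabla f\|_{C^{1/4}}\leq Ct^{-7/8}\|f\|_{L^4}.
\]
Since $\|u\omega\|_{L^4}\leq C\|\nabla\omega\|^2$ and $\|\theta\|_{L^\infty}\leq1$, integration in time gives
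\[
\int_0^T\|\omega_t\|_{C^{1/4}}\dif t\leq C(1+\cE_T+S_T).
\]
By Bernstein's inequality, each dyadic block of $\omega$ is bounded in $L^\infty$ by $C\|\omega\|_{H^1}$. Therefore $\|\omega\|_{C^{1/8}}\leq C\|\omega\|_{H^1}^{1/2}\|\omega\|_{C^{1/4}}^{1/2}$. The Schauder estimate and Cauchy--Schwarz now yield
\[
A_T\leq C\int_0^T\|\omega_t\|_{C^{1/8}}\dif t\leq C\cE_T^{1/4}(1+\cE_T+S_T)^{1/2}.
\]
For the last assertion, use Duhamel's formula with $\|e^{\nu t\Delta}\nabla f\|_{H^{1/4}}\leq Ct^{-3/4}\|f\|_{L^{8/5}}$ and $\|u\omega\|_{L^{8/5}}\leq C\|\omega\|^2$.
\end{proof}

In particular $u\in L^1(0,T;C^{9/8})$. Let $b$ be a planar Brownian motion independent of $F$, and define volume-preserving diffeomorphisms $\psi_t$ by
\[
\psi_t(x)=x+\int_0^tu_{t'}(\psi_{t'}(x))\,\dif t'+\sqrt{2\kappa}\,b_t .
\]
The method of stochastic characteristics and Gr\"onwall's inequality give
\begin{equation}\label{eq:flow}
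\theta_t=\E_b[(\psi_t)_*\theta_0],\qquad L(\psi_t)\leq e^{A_t},\qquad\|D\psi_t\|_{C^{1/8}}\leq Ce^{CA_t},
\end{equation}
where $\E_b$ averages over $b$ only. By Lemma~\ref{lem:push}, for $\delta\in[0,1]$,
\begin{equation}\label{eq:growth}
\|\theta_t\|_{H^{-\delta}}\leq e^{\delta A_t}\|\theta_0\|_{H^{-\delta}}.
\end{equation}

\begin{lemma}[Well-posedness and continuity]\label{lem:cont}
For each $(\omega_0,\theta_0,g,\kappa,F)$ there is a unique solution. Suppose that $\omega^n_0\rightharpoonup\omega_0$ weakly in $L^2$, $\theta^n_0\to\theta_0$ in $\cB$, $(g_n,\kappa_n)\to(g,\kappa)$, and $F^n\to F$ in $C([0,T];H^3)$. Then $\omega^n_T\to\omega_T$ strongly in $L^2$, $\theta^n_T\to\theta_T$ in $\cB$, and $\psi^n_T\to\psi_T$ in $C^1$ for each path $b$.
\end{lemma}
\begin{proof}
Consider two solutions with the same data, and put $w=u-\tilde u$ and $\Theta=\theta-\tilde\theta$. The energy estimate for $w$ gives
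\[
\tfrac{\dif}{\dif t}\|w\|^2\leq2\|\nabla u\|_{L^\infty}\|w\|^2+C\|\Theta\|_{H^{-1}}^2 .
\]
Also $\partial_t\Theta+u\cdot\nabla\Theta-\kappa\Delta\Theta=-\operatorname{div}(w\tilde\theta)$. Duhamel's formula and \eqref{eq:growth} give $\|\Theta_t\|_{H^{-1}}\leq e^{A_T}\int_0^t\|w\|\,\dif t'$. By Gr\"onwall's inequality, $w$ and $\Theta$ vanish.

For a convergent sequence of data, Lemma~\ref{lem:pathwise} bounds $\cE_T$ and $A_T$ uniformly. The equations then bound $\partial_t(\omega^n-F^n)$ in $L^2(0,T;H^{-1})$ and $\partial_t\theta^n$ in $L^\infty(0,T;H^{-2})$. By Arzel\`a--Ascoli, a subsequence of $(\omega^n,\theta^n)$ converges in $C([0,T];H^{-1})$. Thus $u^n$ converges in $C([0,T];L^2)$, and we may pass to the limit in both equations. By uniqueness, the whole sequence converges to $(\omega,\theta)$. The same compactness argument, applied to Galerkin approximations of the vorticity equation with the scalar equation solved exactly, proves existence. (For $F=0$, see~\cite{Cha06,HL05}.)

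The $H^{1/4}$ bound gives $\omega^n_T\to\omega_T$ in $L^2$. Interpolation with the bound on $A_T$ gives $u^n\to u$ in $L^1(0,T;L^\infty)$, so $\psi^n_T\to\psi_T$ uniformly. The H\"older bound in \eqref{eq:flow} upgrades this to convergence in $C^1$.
\end{proof}

We return to the random forcing. By Lemma~\ref{lem:cont}, $(\omega_t,\theta_t)$ is a Feller Markov process on $L^2_0\times\cB$.

\begin{lemma}\label{lem:moments}
There is $\sigma_0>0$, independent of $G$, such that for $|g|\leq G$, $\kappa\geq0$, $0<\sigma\leq\sigma_0$ and all $t,T,k>0$,
\begin{gather}
\E e^{\sigma\|\omega_t\|^2}\leq C_G\exp\big(\sigma e^{-\nu t}\|\omega_0\|^2\big),\qquad\E e^{kA_T}\leq C_{G,T,k,\sigma}\,e^{\sigma\|\omega_0\|^2},\label{eq:expmom}\\
\E\|\omega_t\|^2\leq e^{-\nu t}\|\omega_0\|^2+C_G,\qquad\E A_1\leq C_G(1+\|\omega_0\|^2)^{3/4}.\label{eq:polymom}
\end{gather}
\end{lemma}
\begin{proof}
Let $M_t=2\int_0^t\langle\omega,\dif F\rangle$. Its quadratic variation satisfies $\dif[M]\leq C_\zeta\|\omega\|^2\dif t$. Put $\sigma_0=\nu/(2C_\zeta)$. Using It\^o's formula, Poincar\'e's inequality and $2|g\langle\theta,\partial_1\omega\rangle|\leq\frac\nu2\|\nabla\omega\|^2+C_G$, we find
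\begin{equation}\label{eq:ito}
\dif\|\omega\|^2+\nu\|\nabla\omega\|^2\dif t\leq C_G\,\dif t+\dif M-\sigma_0\,\dif[M].
\end{equation}
Any continuous local martingale $\tilde M$ starting at zero satisfies $\P(\sup(\tilde M-\sigma_0[\tilde M])>y)\leq e^{-2\sigma_0y}$. Integrating \eqref{eq:ito} against $e^{\nu(t'-t)}$ over $t'\in[0,t]$ therefore proves the first bounds in \eqref{eq:expmom} and \eqref{eq:polymom}. Integrating it without a weight gives
\[
\E e^{\sigma\cE_T/2}\leq C_{G,T}\,e^{\sigma\|\omega_0\|^2},\qquad\E\cE_1\leq C_G(1+\|\omega_0\|^2).
\]
By \eqref{eq:pathwise} and Young's inequality, $kA_T\leq\sigma\cE_T/4+C(1+S_T)$. The second bound in \eqref{eq:expmom} follows from Cauchy--Schwarz and Fernique's theorem. The second bound in \eqref{eq:polymom} follows from \eqref{eq:pathwise} and Jensen's inequality.
\end{proof}

\subsection{The passive problem}
In this subsection $g=\kappa=0$, and we write $\varphi_t$ for the flow. Take $m=4$ in case (D), and $\max\{3,\ell-2\}<m<\ell-1$ in case (N). By standard parabolic smoothing~\cite[Chapter~2]{KS12}, $\|\omega_1\|_{H^m}$ is bounded in probability, uniformly for $\omega_0$ in bounded subsets of $L^2_0$. We use the following results, due to~\cite{BBPS22a,BBPS22b} in case (N) and to~\cite{CR26} in case (D).
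\begin{enumerate}
\item[(P1)] The projective process $(\omega_t,\varphi_t(x),[D\varphi_t(x)v])$ on $H^m_0\times\T^2\times\R P^1$ has a unique stationary measure.
\item[(P2)] There is $\lambda_1>0$ such that $t^{-1}\log|D\varphi_t(x)|\to\lambda_1$ almost surely, for almost every $(\omega_0,x)$ under the stationary law.
\item[(P3)] There are $c>0$ and a nondecreasing function $\Psi$ such that, for $\omega_0\in H^m_0$ and $f\in H^1_0$,
\[
\E\|(\varphi_t)_*f\|_{H^{-1}}\leq\Psi(\|\omega_0\|_{H^m})e^{-ct}\|f\|_{H^1}.
\]
\end{enumerate}
In~\cite{BBPS22b}, (P3) is stated for almost every $\omega_0$ under the stationary law. That law has full support, so Lemma~\ref{lem:cont} extends the estimate to every $\omega_0$.

\begin{proposition}\label{prop:passive}
There are $\delta_0\in(0,1)$, $\sigma_1\in(0,\sigma_0/2]$, $N\in\N$ and $\gamma_0,C>0$ with the following property. For $p\geq2$, $\delta=2\delta_0/p$, $T\in N\N$, $\omega_0\in L^2_0$ and $\theta\in H^{-\delta}_0$,
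\begin{equation}\label{eq:passive}
\E\|(\varphi_T)_*\theta\|_{H^{-\delta}}^p\leq Ce^{-\gamma_0T}e^{\sigma_1\|\omega_0\|^2}\|\theta\|_{H^{-\delta}}^p .
\end{equation}
\end{proposition}
\begin{proof}
\textbf{Step 1} (expansion on average). Let $y_t$ be the projective process on $L^2_0\times\T^2\times\R P^1$. It is Feller by Lemma~\ref{lem:cont}. By smoothing and (P1), it has a unique stationary measure $\pi$. For $|v|=1$, put $I_t=\log|D\varphi_t(x)v|$, so that $|I_t|\leq A_t$. The function $\Phi(y)=\E_yI_1$ is continuous, and $|\Phi|\leq C(1+\|\omega\|^2)^{3/4}$ by \eqref{eq:polymom}. We claim that
\begin{equation}\label{eq:unif}
\lim_{N\to\infty}\ \sup_{\|\omega_0\|^2\leq N,\ x,\ v}\big|N^{-1}\E I_N-\bar\lambda\big|=0,\qquad\bar\lambda\coloneqq\int\Phi\,\dif\pi>0 .
\end{equation}

Take any sequence of initial points with $\|\omega_0\|^2\leq N\to\infty$, and let $\pi_N$ be the average of the laws of $y_t$ over $t\in[0,N]$. By \eqref{eq:polymom}, $\int\|\omega\|^2\dif\pi_N\leq C$. Applying \eqref{eq:pathwise} on unit intervals gives $N^{-1}\int_1^N\E\|\omega_t\|_{H^{1/4}}\dif t\leq C$. So $(\pi_N)$ is tight and $\Phi$ is uniformly integrable. Every limit point is stationary, whence $\int\Phi\,\dif\pi_N\to\bar\lambda$. On the other hand, by the Markov property and \eqref{eq:polymom},
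\[
N\int\Phi\,\dif\pi_N=\E\int_0^N(I_{t+1}-I_t)\,\dif t=\E I_N+O(N^{3/4}).
\]
This proves the convergence. The average of $I_N$ over unit vectors $v$ is at least $\log|D\varphi_N(x)|-\log2$, and $\log|D\varphi_N(x)|\geq0$. Thus (P2) and Fatou's lemma give $\bar\lambda\geq\lambda_1>0$.

\textbf{Step 2} (a negative moment). Summing \eqref{eq:polymom} over unit intervals gives $\E A_N\leq C_1(N+\|\omega_0\|^2)$, with $C_1$ independent of $N$. Let $c_1=4C_1+2$ and
\[
Y=c_1\big(\|\omega_N\|^2-\|\omega_0\|^2\big)-I_N,\qquad\hat Y=c_1\big(\|\omega_N\|^2-\|\omega_0\|^2\big)+A_N .
\]
Take $N$ large, so that in particular $e^{-\nu N}\leq1/4$. If $\|\omega_0\|^2\leq N$, then $\E Y\leq Cc_1-\bar\lambda N/2$ by \eqref{eq:unif}. Otherwise, $\E Y\leq Cc_1-(\frac34c_1-2C_1)\|\omega_0\|^2\leq Cc_1-N$. We can therefore fix $N$ such that $\E Y\leq-1$ for all $\omega_0,x,v$.

Put $a=\sigma_0/(2c_1)$. Cauchy--Schwarz and \eqref{eq:expmom} give
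\[
\E e^{a\hat Y}\leq C\exp(-ac_1\|\omega_0\|^2/2).
\]
The right side is at most $1/2$ when $\|\omega_0\|\geq R_1$, for a suitable $R_1$. In that range, Jensen's inequality gives $\E e^{2\delta_0\hat Y}\leq2^{-2\delta_0/a}$ whenever $2\delta_0\leq a$. When $\|\omega_0\|\leq R_1$, we have $\E e^{a|Y|}\leq C$, so $\E e^{2\delta_0Y}\leq1-2\delta_0+C\delta_0^2$ for small $\delta_0$.

Fix a sufficiently small $\delta_0\in(0,1)$ with $2\delta_0\leq a/2$. Set $\sigma_1=2\delta_0c_1$ and $\cW(\omega)=e^{\sigma_1\|\omega\|^2}$. We have found $\rho<1$ such that
\begin{align}
\E\big[\cW(\omega_N)L(\varphi_N)^{2\delta_0}\big]&\leq\rho\,\cW(\omega_0)&&\text{if }\|\omega_0\|\geq R_1,\label{eq:large}\\
\sup_{x,\,|v|=1}\E\big[\cW(\omega_N)|D\varphi_N(x)v|^{-2\delta_0}\big]&\leq\rho\,\cW(\omega_0)&&\text{if }\|\omega_0\|\leq R_1.\label{eq:small}
\end{align}

\textbf{Step 3} (high frequencies). Let $\Pi_J$ be the projection onto frequencies $|k|>J$, and fix $\rho_1\in(\rho,1)$. We claim that, for some $J$ and all $\omega_0$ and $\theta$,
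\begin{equation}\label{eq:high}
\E\big[\cW(\omega_N)\|(\varphi_N)_*\Pi_J\theta\|_{H^{-\delta_0}}^2\big]\leq\rho_1\cW(\omega_0)\|\theta\|_{H^{-\delta_0}}^2 .
\end{equation}
If $\|\omega_0\|\geq R_1$, this follows from \eqref{eq:large} and Lemma~\ref{lem:push}. For $\|\omega_0\|\leq R_1$, consider the measures
\[
\mathfrak m(\cdot)=\E[\cW(\omega_N);\varphi_N\in\cdot\,]/\cW(\omega_0),
\]
which have uniformly bounded mass. Let $\eta>0$. By \eqref{eq:flow}, \eqref{eq:expmom} and Arzel\`a--Ascoli, there is a compact set $\cC$ of area-preserving $C^1$ diffeomorphisms with $\int_{\cC^c}L^{2\delta_0}\dif\mathfrak m\leq\eta$ for all these measures.

Smooth diffeomorphisms are dense in $\Diff^1(\T^2)$. So we can split $\cC$ into finitely many Borel sets $\cC_i$ and find smooth diffeomorphisms $h_i$ such that, for $\varphi\in\cC_i$ and $|\xi|=1$,
\begin{gather*}
L(\varphi\circ h_i^{-1})^{2(1+\delta_0)}\leq1+\eta,\\
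a_i(x,\xi)\coloneqq|\det Dh_i(x)|^{-1}|Dh_i(x)^{-\top}\xi|^{-2\delta_0}\leq(1+\eta)|D\varphi(x)\xi^\perp|^{-2\delta_0}.
\end{gather*}
Here we used that $|P^{-\top}\xi|=|P\xi^\perp|$ for $P\in\mathrm{SL}_2(\R)$.

Write $h_i^*f=f\circ h_i$. The operator $T_i=\jap^{\delta_0}h_i^*\jap^{-2\delta_0}(h_i)_*\jap^{\delta_0}$ is a classical pseudodifferential operator of order zero, with principal symbol $a_i$ on $|\xi|=1$. By \eqref{eq:small}, the principal symbol of $T_{\mathfrak m}=\sum_i\mathfrak m(\cC_i)T_i$ takes values in $[0,(1+\eta)\rho]$. The norm of such an operator modulo compact operators is at most the supremum of its principal symbol; see~\cite[Section~18.1]{Hor85}. Hence
\[
\|\Pi_JT_{\mathfrak m}\Pi_J\|_{L^2\to L^2}\leq(1+\eta)\rho+\eta
\]
for large $J$. One $J$ works for all $\mathfrak m$, because the coefficients $\mathfrak m(\cC_i)$ range over a bounded subset of a finite-dimensional space.

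With $f=\jap^{-\delta_0}\Pi_J\theta$, Lemma~\ref{lem:push} now gives
\[
\int\|\varphi_*\Pi_J\theta\|_{H^{-\delta_0}}^2\dif\mathfrak m\leq(1+\eta)\langle T_{\mathfrak m}f,f\rangle+\eta\|f\|^2 .
\]
For small $\eta$ this proves \eqref{eq:high}.

\textbf{Step 4} (low frequencies and conclusion). Let $U_{j,n}$ be the pushforward by the flow from time $jN$ to time $nN$. Let $d_n$ be the least constant such that
\[
\E\big[\cW(\omega_{nN})\|U_{0,n}\theta\|_{H^{-\delta_0}}^2\big]\leq d_n^2\,\cW(\omega_0)\|\theta\|_{H^{-\delta_0}}^2
\]
for all $\omega_0$ and all mean-zero $\theta$. Define $d_n'$ in the same way, using only those $\theta$ with $\Pi_J\theta=0$. These constants are finite by Step~2, and $d_n$ is submultiplicative by the Markov property.

We show that $d_n'\to0$. It suffices to consider finitely many Fourier modes $f$. By Cauchy--Schwarz and \eqref{eq:expmom},
\[
\frac{\E\big[\cW(\omega_{nN})\|U_{0,n}f\|_{H^{-\delta_0}}^2\big]}{\cW(\omega_0)}\leq C\,\cW(\omega_0)^{-1/2}\big(\E\|U_{0,n}f\|_{H^{-\delta_0}}^4\big)^{1/2}.
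\]
Since $\|U_{0,n}f\|=\|f\|$, the right side is small for large $\|\omega_0\|$, uniformly in $n$. For $\omega_0$ in a bounded set, $\|\omega_1\|_{H^m}$ and $\|(\varphi_1)_*f\|_{H^1}$ are uniformly bounded in probability. Applying (P3) from time $1$, and interpolating between $L^2$ and $H^{-1}$, shows that the right side tends to zero uniformly on that set.

Now put $\theta^{(0)}=\theta$ and $\theta^{(j+1)}=U_{j,j+1}\Pi_J\theta^{(j)}$. Then
\[
U_{0,n}\theta=\theta^{(n)}+\sum_{j<n}U_{j,n}(1-\Pi_J)\theta^{(j)}.
\]
By \eqref{eq:high}, the Markov property and Minkowski's inequality,
\[
d_n\leq\rho_1^{n/2}+\sum_{j<n}d'_{n-j}\,\rho_1^{j/2}\longrightarrow0 .
\]
Submultiplicativity makes this decay exponential, which proves \eqref{eq:passive} for $p=2$.

Finally, the linear map $\theta\mapsto(\varphi_T)_*\theta$ has norm one from $L^2_0$ to $L^\infty(\Omega;L^2)$. Complex interpolation with the case $p=2$, with parameter $2/p$, gives the general case~\cite[Theorem~2.2.6]{HNVW16}.
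\end{proof}

\subsection{Accessibility of mixed states}
Fix $g$ and $\kappa$. By a \emph{control} we mean a continuous piecewise linear path $F$ starting at zero, with values in the span of finitely many $e_k$, $k\in\mathcal Z$. Every control lies in the support of the law of the noise in $C([0,T];H^3)$.

For $x\in L^2_0\times\cB$, let $\cR_t(x)$ be the closure of the set of states reached from $x$ by a control in time at most $t$. Put $\cR(x)=\bigcap_{t>0}\cR_t(x)$. Concatenating controls and using Lemma~\ref{lem:cont}, we see that
\begin{equation}\label{eq:concat}
x'\in\cR_t(x),\quad x''\in\cR_{t'}(x')\quad\Longrightarrow\quad x''\in\cR_{t+t'}(x).
\end{equation}
We write $u_h=\nabla^\perp\Delta^{-1}h$. The next lemma says that buoyancy is negligible over short times.

\begin{lemma}\label{lem:short}
Let $\tau\leq1$, let $F$ be a control, and let $y$ be smooth and of mean zero on $[0,\tau]\times\T^2$. Let $\Phi_t$ be the flow of $u_y$, and set
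\[
f=\partial_ty+u_y\cdot\nabla y-\nu\Delta y-\dot F,\qquad a=\int_0^\tau\|\nabla y\|_{L^\infty}\dif t,\qquad\mathfrak e=\|\omega_0-y_0\|+\int_0^\tau\|f\|\,\dif t+\tau^{1/2}.
\]
Then, with $C=C(g)$,
\[
\|\omega_\tau-y_\tau\|\leq Ce^{Ca}\mathfrak e,\qquad\|\psi_\tau-\Phi_\tau\|_{L^\infty}\leq Ce^{Ca}\Big(\tau^{1/2}\mathfrak e+\sqrt\kappa\sup_{t\leq\tau}|b_t|\Big).
\]
In particular, suppose that $\tau\to0$ along a family for which $\theta_0$ is fixed, $a$ and $\mathfrak e$ stay bounded, and $\Phi_\tau$ converges uniformly to a diffeomorphism $\Phi$. Then $\theta_\tau\to\Phi_*\theta_0$ in $\cB$.
\end{lemma}
\begin{proof}
The difference $\xi=\omega-y$ solves $\partial_t\xi+u\cdot\nabla\xi+u_\xi\cdot\nabla y=\nu\Delta\xi+g\partial_1\theta-f$. Therefore
\[
\tfrac{\dif}{\dif t}\|\xi\|^2+\nu\|\nabla\xi\|^2\leq2\|\nabla y\|_{L^\infty}\|\xi\|^2+2\|f\|\|\xi\|+C,
\]
and so $\sup_{t\leq\tau}\|\xi_t\|^2+\nu\int_0^\tau\|\nabla\xi\|^2\dif t\leq Ce^{Ca}\mathfrak e^2$. It follows that
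\[
\int_0^\tau\|u-u_y\|_{L^\infty}\dif t\leq C\int_0^\tau\|\nabla\xi\|\,\dif t\leq Ce^{Ca}\tau^{1/2}\mathfrak e .
\]
Since $\|\nabla u_y\|_{L^\infty}\leq C\|\nabla y\|_{L^\infty}$, Gr\"onwall's inequality gives the bound on the flows. The last assertion follows from $\langle\theta_\tau,\phi\rangle=\E_b\langle\theta_0,\phi\circ\psi_\tau\rangle$ for smooth $\phi$.
\end{proof}

\begin{proposition}\label{prop:control}
For every $(\omega,\theta)\in L^2_0\times\cB$ we have $(0,0)\in\cR(\omega,\theta)$.
\end{proposition}
\begin{proof}
Let $\cH$ be the set of mean-zero trigonometric polynomials $h$ such that $(\omega+ch,\theta)\in\cR(\omega,\theta)$ for all $c\in\R$ and all states $(\omega,\theta)$. It is a vector space by \eqref{eq:concat}. Below, $\tilde\omega$ is a smooth mean-zero approximation of $\omega$ in $L^2$.

\textbf{Step 1} (forced modes). Let $k\in\mathcal Z$. Apply Lemma~\ref{lem:short} with initial state $(\omega,\theta)$, $F_t=(t/\tau)ce_k$ and $y_t=\tilde\omega+F_t$. As $\tau\to0$, both $a$ and $\int_0^\tau\|f\|\dif t$ are $O(\tau)$, and $\Phi_\tau$ tends to the identity. Hence $\theta_\tau\to\theta$ and
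\[
\limsup_{\tau\to0}\|\omega_\tau-\omega-ce_k\|\leq C\|\omega-\tilde\omega\|.
\]
As $\tilde\omega$ is arbitrary, $e_k\in\cH$.

\textbf{Step 2} (saturation). Let $h\in\cH$ and $B(h)=u_h\cdot\nabla h$. Start from $(\omega+\tau^{-1/2}h,\theta)$, which lies in $\cR(\omega,\theta)$, and take
\[
F=0,\qquad y_t=\tau^{-1/2}h+\tilde\omega-(t/\tau)B(h).
\]
The terms of order $\tau^{-1}$ in $f$ cancel, so $a$ and $\int_0^\tau\|f\|\dif t$ are $O(\tau^{1/2})$. By Lemma~\ref{lem:short}, arguing as in Step~1,
\[
(\omega_\tau-\tau^{-1/2}h,\theta_\tau)\longrightarrow(\omega-B(h),\theta).
\]
The left side lies in $\cR_{2\tau}(\omega,\theta)$ by \eqref{eq:concat}. Therefore $(\omega-B(h),\theta)\in\cR(\omega,\theta)$.

Let $E_k$ be the span of $e_k$ and $e_{-k}$, and suppose that $E_k,E_j\subset\cH$. For $h_1\in E_k$ and $h_2\in E_j$ we have $B(h_1)=B(h_2)=0$, so
\[
B(h_1+ch_2)=c\,(u_{h_1}\cdot\nabla h_2+u_{h_2}\cdot\nabla h_1).
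\]
Since $c\in\R$ is arbitrary, the bracket belongs to $\cH$. On the pair $e^{ik\cdot x},e^{ij\cdot x}$, this bilinear expression equals
\[
(k^\perp\cdot j)\big(|k|^{-2}-|j|^{-2}\big)e^{i(k+j)\cdot x}.
\]
Thus $E_{k+j}\subset\cH$ whenever $k$ and $j$ are not parallel and $|k|\neq|j|$. In case (D), repeated use of this rule, starting from $\mathcal Z$, produces all of $\Z^2\setminus\{0\}$ \cite[Proposition~4.4]{HM06}. In case (N), Step~1 already gives every mode. Because $\cR(\omega,\theta)$ is closed, we conclude that
\begin{equation}\label{eq:reset}
(\omega',\theta)\in\cR(\omega,\theta)\qquad\text{for all }\omega,\omega'\in L^2_0,\ \theta\in\cB .
\end{equation}

\textbf{Step 3} (two shears). Fix $c>0$. The function $y_t=c\tau^{-1}e^{-\nu t}\cos x_2$ solves the unforced Navier--Stokes equation. Apply Lemma~\ref{lem:short} from $(y_0,\theta)$ with $F=0$. Here $a\leq c$ and $\mathfrak e=\tau^{1/2}$, and $\Phi_\tau$ converges to the shear
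\[
\Phi^c(x)=(x_1-c\sin x_2,x_2).
\]
Using \eqref{eq:reset} before and after this motion gives $(0,\theta_\tau)\in\cR_{2\tau}(\omega,\theta)$. Letting $\tau\to0$, we obtain $(0,\Phi^c_*\theta)\in\cR(\omega,\theta)$. Now
\[
\langle\Phi^c_*\theta,e^{ik\cdot x}\rangle=\int\theta(x)e^{ik\cdot x}e^{-ick_1\sin x_2}\dif x .
\]
This is independent of $c$ if $k_1=0$. If $k_1\neq0$, it tends to zero as $c\to\infty$, by the Riemann--Lebesgue lemma. So $\Phi^c_*\theta$ converges in $\cB$ to the average $\bar\theta$ of $\theta$ in $x_1$, and $(0,\bar\theta)\in\cR(\omega,\theta)$.

The same argument with $\cos x_1$ replaces $\bar\theta$ by its average in $x_2$, which is zero.
\end{proof}

\begin{proposition}\label{prop:access}
Let $T\geq1$, $G>0$ and $\delta\in(0,1)$. There is $R_2$ such that, for all $R_3,\eta>0$,
\[
\inf\P\big(\|\omega_T\|<R_2,\ \|\theta_T\|_{H^{-\delta}}<\eta\big)>0,
\]
where the infimum is over $\|\omega_0\|\leq R_3$, $\theta_0\in\cB$, $|g|\leq G$ and $\kappa\in[0,1]$.
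\end{proposition}
\begin{proof}
Consider a solution with $\|\omega_0\|\leq1$ and $F=0$. By Lemma~\ref{lem:pathwise} and \eqref{eq:growth}, there are $R_2$ and $C_2$, depending only on $T$ and $G$, such that $\|\omega_t\|<R_2$ and $\|\theta_t\|_{H^{-\delta}}\leq C_2\|\theta_0\|_{H^{-\delta}}$ for $t\leq T$.

Now take any data. By Proposition~\ref{prop:control}, some control reaches a state with $\|\omega\|\leq1$ and $\|\theta\|_{H^{-\delta}}<\eta/C_2$ in time at most $1$. Keep $F$ constant afterwards. This path realizes the event in the statement. By Lemma~\ref{lem:cont}, so do all nearby paths, and the event has positive probability.

Give the ball $\{\|\omega_0\|\leq R_3\}$ its weak topology. The set of data is then compact and metrizable. By Lemma~\ref{lem:cont} and Fatou's lemma, the probability is lower semicontinuous on this set, so it attains its infimum.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:bouss}}\label{ss:proof}

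\begin{proof}
\textbf{Step 1} (choice of parameters). Take $\sigma_0$ from Lemma~\ref{lem:moments}, and $\delta_0,\sigma_1,N,\gamma_0$ from Proposition~\ref{prop:passive}. Given $q\geq1$, set
\[
p=2q,\qquad\delta=\frac{2\delta_0}p,\qquad\alpha=p+2,\qquad\gamma_*=\frac{\gamma_0}{2p},\qquad V=\frac{\sigma_1}p\|\omega\|^2 .
\]
None of these depends on $G$. The first condition in \eqref{eq:params} holds because $pq/(p-q)=p<\alpha-1$.

Fix $G$. We treat $(g,\kappa)$ as frozen components of the state, and take
\[
Z=L^2_0\times[-G,G]\times[0,\kappa_0],\qquad\cX=Z\times\cB,
\]
where $\kappa_0\in(0,1]$ is chosen in Step~2. The chain is the solution of \eqref{eq:bouss} at multiples of a time $T\in N\N$. Let $\tilde\mu_x$ be the law of $\psi_T$; by \eqref{eq:flow}, the chain has the required form. Let $\mu_z$ be the law of the Navier--Stokes flow $\varphi_T$ with the same initial vorticity.

By Proposition~\ref{prop:passive}, Assumption~\ref{ass:ref} holds with $\beta=Ce^{-2\gamma_*T}$ for large $T$. We have $\alpha\sigma_1/p\leq\sigma_0$. So, when $\alpha e^{-\nu T}\leq1$, \eqref{eq:expmom} gives the bound in Assumption~\ref{ass:lyap} with a constant $K=K(G)$ that is independent of $T$. Fix $T$ so large that the second condition in \eqref{eq:params} holds with $\eps=\beta$ and $\lambda=e^{-\gamma_*T}$.

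\textbf{Step 2} (the three hypotheses). Since $\mathfrak c(\varphi_T,\psi_T)\leq L(\psi_T)^s\leq e^{sA_T}$, \eqref{eq:expmom} gives (i) with a constant $\Lambda$ independent of $\kappa_0$. Theorem~\ref{thm:main} now supplies $R$ and $\chi$, which are also independent of $\kappa_0$. Note that $\chi\leq\alpha/p\leq2$, so
\begin{equation}\label{eq:weight}
q\chi V\leq\sigma_0\|\omega\|^2 .
\end{equation}

We claim that (ii) holds for some $r,\kappa_0>0$. If not, there are states $x_n$ with
\[
V\leq R,\qquad\|\theta^n_0\|_{H^{-\delta}}\to0,\qquad\kappa_n\to0,\qquad\cD(x_n)>\eps .
\]
After passing to a subsequence, $\omega_0^n\rightharpoonup\omega_0$ and $g_n\to g$. The solution with the limiting data has $\theta\equiv0$, so its vorticity solves the Navier--Stokes equation. Couple $\varphi^n_T$ and $\psi^n_T$ through the same noise $F$. By Lemma~\ref{lem:cont}, both converge in $C^1$ to the same diffeomorphism, and thus $\mathfrak c(\varphi^n_T,\psi^n_T)\to0$ almost surely. These random variables are bounded in $L^{2p}$ by \eqref{eq:expmom}. Hence $\cD(x_n)\to0$, a contradiction.

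Finally, (iii) holds with $n_0=1$, by Proposition~\ref{prop:access} and the boundedness of $\cB$ in $H^{-\delta}$.

\textbf{Step 3} (small diffusivity). For $\kappa\leq\kappa_0$, Theorem~\ref{thm:main} and \eqref{eq:weight} give
\begin{equation}\label{eq:block}
\E\Big[e^{q\chi V(\omega_{nT})}\|\theta_{nT}\|_{H^{-\delta}}^q\Big]\leq Ce^{-\gamma n}e^{\sigma_0\|\omega_0\|^2}\|\theta_0\|_{H^{-\delta}}^q .
\end{equation}
Let $A^{(n)}=A_{(n+1)T}-A_{nT}$. By \eqref{eq:growth},
\[
\|\theta_t\|_{H^{-\delta}}\leq e^{\delta A^{(n)}}\|\theta_{nT}\|_{H^{-\delta}}\qquad\text{for }nT\leq t\leq(n+1)T .
\]
By \eqref{eq:expmom}, the conditional expectation of $e^{q\delta A^{(n)}}$ given the past at time $nT$ is at most $Ce^{q\chi V(\omega_{nT})}$. So \eqref{eq:block} implies \eqref{eq:mix}, with $\gamma$ replaced by $\gamma/T$.

The bounds \eqref{eq:expmom} also give $\sup_n\E e^{A^{(n)}}<\infty$. By the Borel--Cantelli lemma, $A^{(n)}=o(n)$ almost surely. The almost sure part of Theorem~\ref{thm:main}, with $\lambda=e^{-\gamma_*T}$, then proves \eqref{eq:rate}.

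\textbf{Step 4} (dissipation and large diffusivity). Let $\kappa>0$, and let $f$ solve the adjoint equation $\partial_tf+u\cdot\nabla f+\kappa\Delta f=0$ on $[0,1]$ with terminal value $f_1$. Energy estimates give
\[
\|f_0\|^2+2\kappa\int_0^1\|\nabla f_t\|^2\dif t=\|f_1\|^2,\qquad\|\nabla f_0\|\leq e^{A_1}\|\nabla f_t\|\quad(0\leq t\leq1).
\]
Hence $\|f_0\|_{H^1}\leq(1+\kappa^{-1})^{1/2}e^{A_1}\|f_1\|$. By interpolation and duality,
\begin{equation}\label{eq:smooth}
\|\theta_1\|_{L^2}\leq(1+\kappa^{-1})^{\delta/2}e^{\delta A_1}\|\theta_0\|_{H^{-\delta}}.
\end{equation}

If $\kappa\leq\kappa_0$, apply \eqref{eq:smooth} on $[nT,nT+1]$, where $n$ is the largest integer with $nT+1\leq t$. Since the $L^2$ norm is nonincreasing, \eqref{eq:block} gives \eqref{eq:diss} as in Step~3.

If $\kappa>\kappa_0$, then $\|\theta_t\|_{H^{-\delta}}\leq\|\theta_t\|_{L^2}\leq e^{-\kappa_0(t-1)}\|\theta_1\|_{L^2}$ for $t\geq1$. Both \eqref{eq:mix} and \eqref{eq:diss} then follow from \eqref{eq:smooth} and \eqref{eq:expmom}, with \eqref{eq:growth} covering $t\leq1$.
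\end{proof}

\begin{thebibliography}{BBPS22b}

\bibitem[ACF26]{ACF26} A.~Agresti, W.~Cooperman and P.~Flynn. Stability of negative-regularity mixing and applications to stochastic fluids. arXiv:2611.03519, 2026.

\bibitem[AS06]{AS06} A.~Agrachev and A.~Sarychev. Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing. \emph{Comm. Math. Phys.} 265, 2006.

\bibitem[BBPS21]{BBPS21} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. Almost-sure enhanced dissipation and uniform-in-diffusivity exponential mixing for advection-diffusion by stochastic Navier--Stokes. \emph{Probab. Theory Related Fields} 179, 2021.

\bibitem[BBPS22a]{BBPS22a} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. Lagrangian chaos and scalar advection in stochastic fluid mechanics. \emph{J. Eur. Math. Soc.} 24, 2022.

\bibitem[BBPS22b]{BBPS22b} J.~Bedrossian, A.~Blumenthal and S.~Punshon-Smith. Almost-sure exponential mixing of passive scalars by the stochastic Navier--Stokes equations. \emph{Ann. Probab.} 50, 2022.

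\bibitem[BFPS24]{BFPS24} J.~Bedrossian, P.~Flynn and S.~Punshon-Smith. Negative regularity mixing for random volume preserving diffeomorphisms. arXiv:2410.19251, 2024.

\bibitem[Cha06]{Cha06} D.~Chae. Global regularity for the 2D Boussinesq equations with partial viscosity terms. \emph{Adv. Math.} 203, 2006.

\bibitem[CR26]{CR26} W.~Cooperman and K.~Rowan. Exponential scalar mixing for the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Invent. Math.} 243:863--959, 2026.

\bibitem[CZ26]{CZ26} D.~Chen and Y.~Zheng. Lagrangian chaos for the 2D Boussinesq equations with a degenerate random forcing. arXiv:2603.26805, 2026.

\bibitem[DD25]{DD25} J.~DeWitt and D.~Dolgopyat. Conservative coexpanding on average diffeomorphisms. arXiv:2503.06855, 2025.

\bibitem[DKK04]{DKK04} D.~Dolgopyat, V.~Kaloshin and L.~Koralov. Sample path properties of the stochastic flows. \emph{Ann. Probab.} 32, 2004.

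\bibitem[FGRT15]{FGRT15} J.~F\"oldes, N.~Glatt-Holtz, G.~Richards and E.~Thomann. Ergodic and mixing properties of the Boussinesq equations with a degenerate random forcing. \emph{J. Funct. Anal.} 269, 2015.

\bibitem[GHM18]{GHM18} N.~Glatt-Holtz, D.~Herzog and J.~Mattingly. Scaling and saturation in infinite-dimensional control problems with applications to stochastic partial differential equations. \emph{Ann. PDE} 4, 2018.

\bibitem[HL05]{HL05} T.~Hou and C.~Li. Global well-posedness of the viscous Boussinesq equations. \emph{Discrete Contin. Dyn. Syst.} 12, 2005.

\bibitem[HM06]{HM06} M.~Hairer and J.~Mattingly. Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing. \emph{Ann. of Math.} 164:993--1032, 2006.

\bibitem[HNVW16]{HNVW16} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis. \emph{Analysis in Banach Spaces, Volume I}. Springer, 2016.

\bibitem[H\"or85]{Hor85} L.~H\"ormander. \emph{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

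\bibitem[KL99]{KL99} G.~Keller and C.~Liverani. Stability of the spectrum for transfer operators. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 28, 1999.

\bibitem[KNRT25]{KNRT25} K.~Koike, V.~Nersesyan, M.~Rissel and M.~Tucsnak. Relaxation enhancement by controlling incompressible fluid flows. arXiv:2506.22233, 2025.

\bibitem[KS12]{KS12} S.~Kuksin and A.~Shirikyan. \emph{Mathematics of Two-Dimensional Turbulence}. Cambridge University Press, 2012.

\bibitem[MT09]{MT09} S.~Meyn and R.~Tweedie. \emph{Markov Chains and Stochastic Stability}, second edition. Cambridge University Press, 2009.

\bibitem[Ner15]{Ner15} V.~Nersesyan. Approximate controllability of Lagrangian trajectories of the 3D Navier--Stokes system by a finite-dimensional force. \emph{Nonlinearity} 28, 2015.

\end{thebibliography}

\end{document}
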